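\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},textwidth=420pt,heightrounded]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SH}{\mathbb{SH}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
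\newcommand{\cW}{\mathcal{W}}
\newcommand{\sft}{\mathsf{t}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\var}{\vartheta}
\newcommand{\hvar}{\widehat{\vartheta}}
\newcommand{\ttr}{\tau_{\mathrm{tr}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}

\title[Intrinsic mirror symmetry for Calogero--Moser spaces]{Intrinsic mirror symmetry for Calogero--Moser spaces and spherical DAHAs of all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple algebraic group $G$, we determine the intrinsic mirror of the multiplicative Calogero--Moser space of $G$ with very general parameters. Counts of rational curves in this space produce the spherical double affine Hecke algebra of the Langlands dual group at $q=1$. We also prove that the quantum theta functions form a basis of this algebra when $q$ is a variable. For $G=PGL(2)$, we recover the mirror of a cubic surface with three nodes found by Bousseau and Chattopadhyay.
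\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Intrinsic mirror symmetry for Calogero--Moser spaces}

Let $U$ be a complex log Calabi--Yau variety with maximal boundary. Intrinsic mirror symmetry \cite{GHK,GS,KY} attaches to $U$ a commutative algebra $R_U$ with a basis of theta functions $\var_p$, indexed by the contact orders $p$ that a curve can have at infinity. The product is governed by the \emph{Frobenius structure property}: the coefficient of $\var_0=1$ in $\var_{p_1}\cdots\var_{p_k}$ counts the rational curves of fixed general modulus that have contact orders $p_1,\dots,p_k$ and pass through a general point. This property was conjectured in the first arXiv version of \cite{GHK}, and proved for large classes of varieties in \cite{KY,Man}. We take it as the definition of $R_U$, and we count curves in the smooth locus when $U$ is singular; see \S\ref{sec_def_mirror}.

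Bousseau and Chattopadhyay \cite{BC} computed the mirror algebra of the complement of a triangle of lines in a cubic surface with three nodes. They found the spherical double affine Hecke algebra (DAHA) of $SL(2)$ at $q=1$. Their surface is the first member of a series of varieties indexed by simple groups, and we treat the whole series.

Let $G$ be a connected simple algebraic group of any isogeny type, with maximal torus $T_G$, Weyl group $W$ and Langlands dual group $G^\vee$. Let $\SH_{q,\sft}(G)$ be Cherednik's spherical DAHA, with both lattices equal to the character lattice of $T_G$. It has one Hecke parameter for each root length, and it is commutative at $q=1$. The \emph{multiplicative Calogero--Moser space}
\[
U_{G,\sfs}=\Spec \SH_{1,\sfs}(G)
\]
is a deformation of $(T_G\times T_G)/W$, and is singular in general. It carries a natural divisor $E_\theta$ for each root length. We record the degree of a curve along $E_\theta$ by a variable $t_\theta$, and write $t=(t_\theta)$.

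\begin{thm}\label{thm_intro_1}
Let $G$ be any connected simple algebraic group, and let $U=U_{G,\sfs}$ with $\sfs$ very general. The intrinsic mirror algebra $R_U$ exists over the polynomial ring $\C[t]$, and there is an isomorphism of $\C[t]$-algebras
\[
R_U\simeq \SH_{1,-t}(G^\vee)\,.
\]
In other words, the mirror family of $U_{G,\sfs}$ is the family of the spaces $U_{G^\vee,-t}$.
\end{thm}

The algebra $R_U$ is computed by a scattering diagram. Replacing its incoming walls by quantum dilogarithms defines quantum theta functions $\hvar_p$, which are a priori formal series with coefficients in $\C_q=\C[q^{\pm 1/m}]$, for a suitable integer $m$. We denote by $\widehat R_U$ their span over $\C_q[t]$. For a root $\alpha$ of $G^\vee$, put $q_\alpha=q^{(\alpha,\alpha)/2}$, where short roots have square length $2$.

\begin{thm}\label{thm_intro_2}
For every $G$, the quantum theta functions of $U_{G,\sfs}$ are Laurent polynomials, $\widehat R_U$ is closed under multiplication, and there is an isomorphism of $\C_q[t]$-algebras
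\[
\widehat R_U\simeq \SH_{q,\sft}(G^\vee)\,,\qquad \sft_\alpha=-q_\alpha^{1/2}t_\alpha\,.
\]
\end{thm}

For $G=PGL(2)$, the space $U$ is the surface of \cite{BC}. Theorem \ref{thm_intro_1} then gives the equation of \cite[Theorem 1.1]{BC}, as we check in \S\ref{sec_cubic}, and Theorem \ref{thm_intro_2} gives the algebra of \cite[Corollary 1.5]{BC}. The parameters $q$ and $t^2$ of \cite{BC} are our $q^{1/2}$ and $t$. In dimension two, the quantum scattering diagram is also described by higher genus Gromov--Witten invariants \cite{Bou_vertex,BC}. We claim no such description in higher dimension.

The computations for cubic surfaces in \cite{Bou_skein,BC,GHKS} list the curves on one ray, use a $PSL(2,\Z)$ symmetry to reach the other rays, and then enumerate broken lines. In higher rank we do not list the walls. We compute their ordered product, and control all theta functions at once by factorizing it.

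\subsection{Mirror symmetry for character varieties}

Let $\sfs\in\C^*$ not be a root of unity. Denote by $\mathrm{Ch}^{\sfs}(SL(n))$ the character variety of $SL(n)$-local systems on the once-punctured torus whose monodromy around the puncture is conjugate to $\mathrm{diag}(\sfs,\dots,\sfs,\sfs^{1-n})$. Denote by $\mathrm{Ch}^{\sfs}(PGL(n))$ its quotient by $(\Z/n\Z)^2$. Oblomkov \cite{Ob} identified the analogous variety for $GL(n)$ with the spectrum of the spherical DAHA at $q=1$. Fixing the two determinants gives $\mathrm{Ch}^{\sfs}(G)=U_{G,\sfs}$ for $G=SL(n)$ and $G=PGL(n)$. Theorem \ref{thm_intro_1} therefore has the following consequence.

\begin{cor}
Let $n\geq 2$ and let $\sfs$ be very general. For every $t\in\C^*$ that is not a root of unity, the fiber over $t$ of the intrinsic mirror family of $\mathrm{Ch}^{\sfs}(PGL(n))$ is $\mathrm{Ch}^{-t}(SL(n))$. The same holds with $SL(n)$ and $PGL(n)$ exchanged.
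\end{cor}

The case $n=2$ corresponds to \cite[Corollary 1.4]{BC}. For $n\geq 3$ the conjugacy class above is not regular, so the corollary is an analogue of \cite[Conjecture 1.3]{BC}. We do not prove that conjecture, which concerns general conjugacy classes.

\subsection{Cluster structures and spherical double affine Hecke algebras}

Our proof passes through a toric model of $U_{G,\sfs}$, whose construction uses several known ideas. The underlying seed is that of a $Q$-system, with one more vertex for each dominant root, following the rule for adding matter to a BPS quiver \cite{ACCERV}. Quantum $Q$-systems were solved by limits of Macdonald operators in classical types in \cite{DFK}, and related to the affine Grassmannian of $GL(n)$ in \cite{CW}. Schrader and Shapiro \cite{SS} obtained cluster structures on Coulomb branches of quivers without loops, by combining a Whittaker transform with pole and zero conditions in the style of \cite{GKV}. We follow their strategy in \S\ref{sec_CM}, and define the Whittaker series by a fermionic recursion as in \cite{FFJMM}.

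We use the language of \cite{GHKK,KS} for scattering diagrams, and Mandel's theorem \cite{Man} to pass to curve counts. The main difficulty is to prove that all theta functions are finite sums and that they span the spherical DAHA. Already in rank one, the cluster complex lies in a half-space, so the usual criterion of \cite{GHKK} does not apply. When $G$ is not simply laced, the quantum positivity theorem of \cite{DM} is not available either. Our argument uses no positivity.

\subsection{Outline of the paper}
In \S\ref{sec_CM}, we construct the toric model. We compute its scattering diagram in \S\ref{sec_scattering}, and deduce Theorem \ref{thm_intro_2} in \S\ref{sec_quantum}. In \S\ref{sec_mirror}, we set $q=1$, count curves, and prove Theorem \ref{thm_intro_1}.

\section{Calogero--Moser spaces}\label{sec_CM}

We recall the spherical DAHA in \S\ref{sec_daha}, embed it in a quantum torus in \S\ref{sec_whittaker}, and describe the resulting geometry in \S\ref{sec_toric}.

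\subsection{The spherical DAHA}\label{sec_daha}

Let $\Sigma$ be a reduced irreducible root system, with Weyl group $W$, simple roots $\alpha_i$, fundamental weights $\omega_i$, root lattice $Q$ and weight lattice $P$. Put $Q_+=\sum_i\Z_{\geq0}\alpha_i$ and $\rho=\sum_i\omega_i$, and write $\nu\leq\mu$ if $\mu-\nu\in Q_+$. Short roots have square length $2$, and
\[
d_\alpha=\tfrac12(\alpha,\alpha)\,,\qquad \alpha^\vee=\alpha/d_\alpha\,,\qquad q_\alpha=q^{d_\alpha}\,,\qquad \ell(\nu)=\sum_{\alpha>0}(\nu,\alpha^\vee)\,.
\]
Let $\Theta$ be the set of dominant roots. Take variables $t=(t_\theta)_{\theta\in\Theta}$, and put $t_\alpha=t_\theta$ for $\alpha\in W\theta$ and $\sft_\alpha=-q_\alpha^{1/2}t_\alpha$. We write $\deg_t$ for the total degree in $t$, and $[n]_+=\max(n,0)$. Let $\C_q=\C[q^{\pm1/m}]$ with $m$ sufficiently divisible, and let $\FF$ be its fraction field. By $q=1$ we mean $q^{1/m}=1$. For $n\in\Z$ and $\nu\in P$, put
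\[
(a;q)_n=\frac{(a;q)_\infty}{(q^na;q)_\infty}\,,\qquad
\Delta_\nu=\prod_{\alpha>0}(\sft_\alpha x^\alpha;q_\alpha)_{(\nu,\alpha^\vee)}\,,
\]
where $(a;q)_\infty=\prod_{k\geq0}(1-q^ka)$.

Let $\TT$ be the quantum torus over $\C_q$ spanned by the monomials $x^\lambda y^\mu$ with $\lambda,\mu\in P$, where $y^\mu x^\lambda=q^{(\lambda,\mu)}x^\lambda y^\mu$. We write $\C_q[P]$ for the span of the $x^\lambda$. On the lattice $\Lambda=P\oplus P\oplus\Z^\Theta$, define
\[
z^{(\lambda,\mu,a)}=q^{(\lambda,\mu)/2}x^\lambda y^\mu t^a\,,\qquad
\{(\lambda,\mu,a),(\lambda',\mu',a')\}=(\mu,\lambda')-(\lambda,\mu')\,.
\]
Then $z^pz^{p'}=q^{\{p,p'\}/2}z^{p+p'}$. We omit the component $a$ when it is zero.

Let $\cK$ be the localization of $\C_q[P]$ at all binomials $1-q^rx^\beta$ with $\beta\in Q\setminus\{0\}$. The \emph{direction} of such a binomial, and of its factors, is the line through $\beta$. For a root $\alpha$, let $\cO_\alpha\subset\cK$ be the ring of functions with no pole of direction $\alpha$. Let $\cD=\bigoplus_\nu\cK y^\nu$ be the ring of $q$-difference operators on $\cK$. Its completion $\widehat\cD$ consists of the series $f=\sum f_\nu y^\nu$ supported in a finite union of sets $\mu-Q_+$. A \emph{leading term} of $f$ is a nonzero term $f_\mu y^\mu$ with $\mu$ maximal.

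We call $f\in\cD$ \emph{$\alpha$-regular} if, for each $\mu\in P$, the operator $\sum_{\nu\in\mu+Q}f_\nu y^\nu$ maps $\cO_\alpha^{s_\alpha}$ to $\cO_\alpha$. Let $\cS$ be the set of $W$-invariant elements of $\cD$ that are $\alpha$-regular for all $\alpha\in\Sigma$ and have poles only in root directions. For $f\in\widehat\cD[t]$ and $\alpha\in\Sigma$, we also consider the condition
\begin{equation}\tag{$Z_\alpha$}
f_\nu \text{ is divisible by } (\sft_\alpha x^\alpha;q_\alpha)_{[(\nu,\alpha^\vee)]_+}\text{ in }\cK[t]\text{ for all }\nu\in P\,.
\end{equation}

We now recall the DAHA in its polynomial representation \cite{Ch,Mac}. The group $\widehat W=P\rtimes W$ acts on $\cK$, with $\mu\in P$ acting as $y^\mu$. An affine root is a pair $a=(\alpha,k)\in\Sigma\times\Z$. It is positive if $k>0$, or if $k=0$ and $\alpha>0$. Put $x^a=q_\alpha^kx^\alpha$ and $\sft_a=\sft_\alpha$. The DAHA $\HH$ is the $\C_q[t]$-subalgebra of $\cK[t]\rtimes\widehat W$ generated by the $x^\lambda$, the elements of $\widehat W$ of length zero, and the operators
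\[
T_a=\sft_a+\frac{1-\sft_ax^a}{1-x^a}(s_a-1)
\]
for the simple affine roots $a$. It acts on $\cD[t]$ by $y^\nu w\cdot f=y^\nu w(f)$. The \emph{spherical DAHA} is the subalgebra
\[
\SH=(\HH\cdot1)^W\subset\cD[t]\,.
\]
After inverting $\sum_{w\in W}\sft_w$, the map $h\mapsto h\cdot 1$ identifies $e\HH e$ with $\SH$, where $e=\sum_WT_w/\sum_W\sft_w$ is the symmetrizing idempotent.

The algebra $\SH$ is graded by $(P/Q)^2$, using the exponents of $x$ and $y$. If $G$ has root system $\Sigma$ and character lattice $L$, then $\SH_{q,\sft}(G)$ is the part with degrees in $(L/Q)^2$. Special values of $q$ and $\sft$ are obtained by base change.

\begin{lemma}\label{lem_daha}
\begin{itemize}
\item[(i)] Every element of $\SH$ lies in $\cS[t]$ and satisfies $(Z_\alpha)$ for all $\alpha\in\Sigma$.
\item[(ii)] Let $\mu$ be dominant and $0\neq\varphi\in\C_q[P]^{W_\mu}$. There is $f\in\SH$ with $\deg_tf\leq\ell(\mu)$ whose only leading term is
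$\varphi\,\Delta_\mu\prod_{\alpha>0}(x^\alpha;q_\alpha)^{-1}_{(\mu,\alpha^\vee)}\,y^\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Consider the elements of $\cD$ that are regular for all roots and have poles only in root directions. They include $1$, and they are stable under the $x^\lambda$ and under $\widehat W$. They are also stable under $\partial_a=(1-x^a)^{-1}(1-s_a)$ for $a=(\alpha,k)$. Indeed, $1-x^a$ is a unit of $\cO_{\alpha'}$ for $\alpha'\neq\pm\alpha$, while $\partial_a$ preserves $\cO_\alpha$ and $(\partial_a\cdot f)(\psi)=\partial_a(f(\psi))$ for $\psi\in\cO_\alpha^{s_\alpha}$. Hence $\SH\subset\cS[t]$.

For $w\in\widehat W$, let $\mathrm{Inv}(w)=\{a>0\mid w^{-1}a<0\}$. Since $\mathrm{Inv}(ww')\subset\mathrm{Inv}(w)\cup w\,\mathrm{Inv}(w')$, the sums $\sum h_ww$ in which $h_w$ is divisible by $\prod_{a\in\mathrm{Inv}(w)}(1-\sft_ax^a)$ form a ring. This ring contains $\HH$. For $\alpha>0$ and $w\in y^\nu W$, the set $\mathrm{Inv}(w)$ contains $(\alpha,k)$ for $0\leq k<(\nu,\alpha^\vee)$. This proves $(Z_\alpha)$ for $\alpha>0$, and $W$-invariance gives it for all $\alpha$.

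(ii) We use standard facts on $\widehat W$ from \cite[Chapter 2]{Mac}. Let $\mu^-\in W\mu$ be antidominant, and let $v\in y^{\mu^-}W$ be the shortest element of $Wy^\mu W$. Let $w$ run over the shortest representatives of $W/W_{\mu^-}$, and let $w_1$ be the longest of these. The products $wv$ are reduced, and $w_1v=y^\mu$ has length $\ell(\mu)$ and is shortest in $y^\mu W$. Put
\[
f=\sum_wT_w\cdot f'\,,\qquad f'=w_1^{-1}(\varphi)\,T_v\cdot1\,.
\]
If a simple reflection $s\in W$ fixes $\mu^-$, then $T_sT_v=T_vT_{s'}$ for a simple reflection $s'\in W$. So $f'$ is $W_{\mu^-}$-invariant. Therefore $f$ is a scalar multiple of $e\cdot f'$, and is $W$-invariant. Each $T_a$ is linear in $t$, which gives the degree bound. Finally, for $w\in\widehat W$, the element $T_w$ equals $\prod_{a\in\mathrm{Inv}(w)}\frac{1-\sft_ax^a}{1-x^a}\,w$ plus terms that are lower in the Bruhat order. This gives the leading term.
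\end{proof}

\subsection{The Whittaker transform}\label{sec_whittaker}

Consider the linearly independent vectors
\begin{equation}\label{eq_seed}
\gamma_{i,1}=(0,-\alpha_i,0)\,,\qquad\gamma_{i,2}=(-\alpha_i,\alpha_i,0)\,,\qquad\gamma_\theta=(\theta,0,e_\theta)\quad(\theta\in\Theta)
\end{equation}
of $\Lambda$, where $(e_\theta)$ is the standard basis of $\Z^\Theta$. We denote them by $\gamma_j$, $j\in J$. We write $d_j$ and $q_j$ for $d_\alpha$ and $q_\alpha$, where $\alpha$ is the root that appears in $\gamma_j$. Let $\Psi_q(z)=(-q^{1/2}z;q)_\infty^{-1}\in\FF[\![z]\!]$ be the quantum dilogarithm, and put $\Psi_j=\Psi_{q_j}(z^{\gamma_j})$ and $\overline\Psi_j=\Psi_{q_j}(z^{-\gamma_j})$. With $n=\{p,\gamma_j\}/d_j\in\Z$, we have
\begin{equation}\label{eq_Ad}
\Ad\Psi_j(z^p)=(-q_j^{1/2}z^{\gamma_j};q_j)_n^{-1}z^p\,,\qquad
\Ad\overline\Psi_j\Ad\Psi_j(z^p)=z^{p-n\gamma_j}\,.
\end{equation}
The second formula is an identity of rational expressions. Define
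\begin{align*}
\cU_0&=\{F\in\TT\mid \Ad\Psi_j(F)\in\TT\text{ for all }j\in J\setminus\Theta\}\,,\\
\cU&=\{F\in\TT[t]\mid\Ad\Psi_j(F)\in\TT[t]\text{ for all }j\in J\}\,.
\end{align*}
By \eqref{eq_Ad}, $\cU$ consists of the elements of $\cU_0[t]$ that satisfy $(Z_\theta)$ for all $\theta\in\Theta$. These definitions also make sense after specializing $q$ and $t$.

Put $\Psi_{\rm I}=\prod_i\Psi_{i,1}$ and $\Psi_{\rm II}=\prod_i\Psi_{i,2}$. In each product the factors commute. Let $\tau_0(\lambda,\mu,a)=(\lambda+\mu,\mu,a)$. It acts on $\widehat\cD$ by $z^p\mapsto z^{\tau_0p}$, and we put $\tau=\Ad\Psi_{\rm I}^{-1}\circ\tau_0$. There is a unique series $\cW=1+\sum_{\beta>0}w_\beta y^{-\beta}$ with $w_\beta\in\cK\otimes\FF$ such that
\begin{equation}\label{eq_W}
\cW=\tau_0(\cW)\Psi_{\rm I}\,.
\end{equation}
Indeed, \eqref{eq_W} expresses $(1-q^{(\beta,\beta)/2}x^{-\beta})w_\beta$ as an $\FF$-linear combination of the $x^{-\beta'}w_{\beta'}$ with $0\leq\beta'<\beta$. In particular, all poles of $\cW$ have directions in $Q_+$. A function $\psi$ with such poles has an expansion $\psi^\downarrow$ in the variables $x^{-\alpha_i}$, and an expansion $\psi^\uparrow$ in the variables $x^{\alpha_i}$. By induction on $\beta$,
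\begin{equation}\label{eq_support}
w_\beta^\downarrow\text{ is supported in }-Q_+\,,\qquad w_\beta^\uparrow\text{ is supported in }\beta+Q_+\,.
\end{equation}
Moreover, $\cW^\downarrow=\cdots\tau_0^2(\Psi_{\rm I})\tau_0(\Psi_{\rm I})\Psi_{\rm I}$. So by \eqref{eq_Ad}, the expansions of $\Ad\cW^{\pm1}(z^p)$ have coefficients in $\C_q$. Clearing denominators, we see that $\Ad\cW$ is an automorphism of $\widehat\cD$, and hence can be specialized at $q=1$.

Put $\varepsilon_\alpha=\sqrt{-1}\,q_\alpha^{1/4}$. Let $\kappa_\alpha$ be the automorphism of $\widehat\cD$ that fixes $\cK$ and sends $y^\nu$ to $\varepsilon_\alpha^n(x^{-\alpha};q_\alpha^{-1})_n^{-1}y^\nu$, where $n=(\nu,\alpha^\vee)$. The $\kappa_\alpha$ commute with each other and with $\tau_0$. The \emph{Whittaker transform} is
\[
\iota=\kappa\circ\Ad\cW\,,\qquad\kappa=\prod_{\alpha>0}\kappa_\alpha\,.
\]
It respects the grading by $(P/Q)^2$, and \eqref{eq_W} gives $\iota\tau=\tau_0\iota$.

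We first treat one simple root. Fix $i$, and write $\alpha$, $\omega$, $s$ for $\alpha_i$, $\omega_i$, $s_{\alpha_i}$. Define $\tau_i$ and $\cW_i$ as above, with $\Psi_{i,1}$ in place of $\Psi_{\rm I}$, and put $\iota_i=\kappa_\alpha\circ\Ad\cW_i$. Extending scalars to $\FF$, let $\cN$ be the algebra of $s$-invariant $\alpha$-regular elements of $\cD$. It contains
\[
M_k=\varepsilon_\alpha(1+s)\Bigl(\frac1{1-x^{-\alpha}}z^{(k\omega,\omega)}\Bigr)=\tau_0^k(M_0)\,.
\]

\begin{lemma}\label{lem_rank_one}
\begin{itemize}
\item[(i)] The algebra $\cN$ is generated by $\cO_\alpha^s$, $M_0$, $M_{-1}$ and the $y^\nu$ with $\nu\perp\alpha$. In particular, it is graded by $P/\Z\alpha$. The leading terms of its homogeneous elements are exactly the terms $\varphi\,(x^\alpha;q_\alpha)_n^{-1}y^\nu$ with $n=(\nu,\alpha^\vee)\geq0$ and $0\neq\varphi\in\cO_\alpha$, where $\varphi$ is $s$-invariant if $n=0$.
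\item[(ii)] We have $\iota_i(z^{(k\omega,\omega)})=M_k$ for $k=0,-1$.
\item[(iii)] The elements of $\iota_i^{-1}(\cN)$ have no pole of direction $\alpha$.
\item[(iv)] The elements of $\iota_i(\cU_0)$ are finite $s$-invariant sums. This also holds at $q=1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $f\in\cN$ be supported in one coset of $Q$. Let $\nu$ be maximal in the intersection of the support with a coset of $\Z\alpha$. By $s$-invariance, $n=(\nu,\alpha^\vee)\geq0$, and the other points of this intersection are among the $\nu-k\alpha$ with $1\leq k\leq n$.

For $\chi\in\cO_\alpha^s$, the operation $f\mapsto f\chi-y^{\nu'}(\chi)f$ preserves $\alpha$-regularity. It removes the term $y^{\nu'}$ and multiplies $f_\nu$ by $y^\nu(\chi)-y^{\nu'}(\chi)$. If $\nu'\notin\nu+\Z\alpha$, a suitable $\chi=x^\lambda$ with $\lambda\perp\alpha$ makes this factor a unit. If $\nu'=\nu-k\alpha$, then $\chi=x^\omega+x^{\omega-\alpha}$ makes it a unit times $1-q_\alpha^{n-k}x^\alpha$. Removing all terms other than $y^\nu$ and applying the result to $1$, we get $(x^\alpha;q_\alpha)_nf_\nu\in\cO_\alpha$. If $n=0$, then $f_\nu$ is $s$-invariant.

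Conversely, $\cO_\alpha=\cO_\alpha^s\oplus\cO_\alpha^sx^{-\omega}$. So for $n\geq1$, every term in the statement is the leading term of an element of $(\cO_\alpha^sM_0+\cO_\alpha^sM_{-1})M_0^{n-1}y^{\nu-n\omega}$. Subtracting such elements repeatedly proves (i).

(ii) Put $r=(\omega,\omega)$, $\eta=2\omega-\alpha$ and $\xi=x^\alpha$. In $q^{-r(l-k)/2}M_kM_l$, the terms in $y^{2\omega}$ and $y^{2\omega-2\alpha}$ depend only on $k+l$. The remaining term is $\varepsilon_\alpha^2\,b_{l-k}\,z^{((k+l)\eta/2,\eta)}$, where
\[
b_n=\frac{(q_\alpha\xi)^{-n/2}}{(1-\xi^{-1})(1-q_\alpha\xi)}+\frac{(\xi/q_\alpha)^{n/2}}{(1-\xi)(1-q_\alpha\xi^{-1})}\,.
\]
One checks that $b_1=b_{-1}$ and $b_{-2}=b_0-1$. Therefore
\[
M_{-1}M_0=q^rM_0M_{-1}\,,\qquad q^rM_1M_{-1}=M_0^2+q_\alpha^{1/2}y^\eta\,.
\]
We have $P=\Z\omega\oplus(P\cap\alpha^\perp)$. By the first relation, there is a continuous automorphism $\iota'$ of $\widehat\cD$ that sends $z^{(k\omega,\omega)}$ to $M_k$ for $k=0,-1$, and fixes $x^\lambda y^\mu$ for $\lambda,\mu\perp\alpha$. It agrees with $\kappa_\alpha$ on leading terms. By \eqref{eq_Ad}, $q^r\tau_i(y^\omega)z^{(-\omega,\omega)}=y^{2\omega}+q_\alpha^{1/2}y^\eta$, so the second relation gives $\iota'\tau_i=\tau_0\iota'$.

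Thus $\iota''=\iota'\iota_i^{-1}$ commutes with $\tau_0$ and preserves leading terms. The only series fixed by $\tau_0$ are the functions of $x$. Applying this to $\iota''(x^\lambda)$, and then to $y^{-\mu}\iota''(y^\mu)$, we find that $\iota''$ is the identity.

(iii) It suffices to check this on the generators, and by (ii) only $\cO_\alpha^s$ remains. Let $\chi=x^\omega+x^{\omega-\alpha}$. Since $\chi M_0=q^{-r/2}M_1+q^{r/2}x^\eta M_{-1}$, the element $\iota_i^{-1}(\chi)$ is a Laurent polynomial. The ring $\FF[P]^s$ is generated by $\chi$ and the $x^\lambda$ with $\lambda\perp\alpha$. So for $\psi\in\FF[P]^s$, the element $\iota_i^{-1}(\psi)$ is a Laurent polynomial with leading term $\psi$. If $\psi$ is a unit of $\cO_\alpha$, the inverse of this element has coefficients in $\cO_\alpha$. Since $\cO_\alpha^s$ is obtained from $\FF[P]^s$ by inverting such $\psi$, this proves (iii).

(iv) The vectors $\gamma_{i,1},\gamma_{i,2}$ form an acyclic seed of full rank. Its cluster is $\{y^\omega,z^{(-\omega,\omega)}\}$, and its frozen monomials are the $x^\lambda y^\mu$ with $\lambda,\mu\perp\alpha$. For such a seed, the elements that stay Laurent under each mutation are generated by the frozen monomials, the cluster and the mutated variables. This is \cite[\S7]{BZ}, and \cite[Theorem 1.18]{BFZ} at $q=1$. The four variables are $\tau_i^k(y^\omega)$ for $-2\leq k\leq1$, and $\iota_i$ sends them to the $M_k$.
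\end{proof}

\begin{lemma}\label{lem_laurent}
We have $\iota^{-1}(\cS)\subset\cU_0$.
\end{lemma}

\begin{proof}
Let $f\in\cS$ and $F=\iota^{-1}(f)$. Fix $i$ as above. Put $\cV=\kappa_\alpha(\cW\cW_i^{-1})$ and $\kappa'=\kappa\kappa_\alpha^{-1}$. Then
\[
\iota=\kappa'\circ\Ad\cV\circ\iota_i\,,\qquad\cV=\tau_0(\cV)\prod_{k\neq i}\iota_i(\Psi_{k,1})\,.
\]
For $k\neq i$ we have $(-\alpha_k,\alpha^\vee)\geq0$, so $\iota_i(y^{-\alpha_k})\in\cN$. By Lemma \ref{lem_rank_one}(i), $\cN$ is stable under $\tau_0^{\pm1}$. It is also stable under $\kappa'^{\pm1}$, because $\kappa'$ commutes with $s$ and multiplies each $y^\nu$ by a unit of $\cO_\alpha$.

The operator $1-\tau_0$ multiplies the coefficient of $y^\nu$ by $1-q^{(\nu,\nu)/2}x^\nu$, which is a unit of $\cO_\alpha$ for $\nu\in Q\setminus\Z\alpha$. By the description of leading terms, $1-\tau_0$ is bijective on each piece of $\cN$ of nonzero degree in $Q/\Z\alpha$. It is injective on all series of such a degree. The component of $\cV$ of degree zero is $1$. So by induction on the degree, all components of $\cV$ lie in $\cN$. Hence so do all components of $\iota_i(F)=\Ad\cV^{-1}(\kappa'^{-1}f)$.

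Let $\Xi$ be the set of directions of the poles of $F$. By Lemma \ref{lem_rank_one}(iii), it does not contain $\alpha_i$. The maps $\iota_i^{\pm1}$ create no poles in other directions, and the components of $\iota_i(F)$ are $s$-invariant. So $\Xi$ is stable under $s$. Since $i$ was arbitrary, $\Xi$ is $W$-stable and contains no simple root. On the other hand, every direction in $\Xi$ is spanned by an element $\beta$ of $Q_+$. The orbit $W\beta$ then lies in $Q_+\cup-Q_+$, and it meets both sets because its sum is zero. So some simple reflection sends an element of $W\beta\cap Q_+$ into $-Q_+$, and this element is a multiple of a simple root. Thus $\Xi$ is empty, and every $F_\nu$ is a Laurent polynomial.

By \eqref{eq_support}, there is a finite set $K\subset P$ such that every $F_\nu$ is supported in both $K-Q_+$ and $K-\nu+Q_+$. This bounds the height of $\nu$ from below, so $F\in\TT$. Since $\cS$ is stable under $\tau_0^{\pm1}$, we also have $\tau^{\pm1}(F)\in\TT$. That is, $\Ad\Psi_{\rm I}(F)$ and $\Ad\Psi_{\rm I}^{-1}(\tau_0F)$ lie in $\TT$. The factors in \eqref{eq_Ad} for different $i$ are coprime, so the same holds with $\Psi_{i,1}$ in place of $\Psi_{\rm I}$. Finally, $\overline\Psi_{i,1}=\tau_0(\Psi_{i,2})$, so the second formula in \eqref{eq_Ad} gives $\Ad\Psi_{i,2}(F)\in\TT$.
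\end{proof}

Let $\Pi$ be the set of pairs $(\lambda,\mu)\in P\oplus P$ such that $\mu$ is dominant and $\lambda$ is dominant for $W_\mu$.

\begin{thm}\label{thm_cluster}
The map $\iota$ is an isomorphism from $\cU$ to $\SH$, and $\tau$ is an automorphism of $\cU$. The algebra $\cU$ has a $\C_q[t]$-basis $(u_{\lambda,\mu})_{(\lambda,\mu)\in\Pi}$ such that $\deg_tu_{\lambda,\mu}=\ell(\mu)$ and the only leading term of $u_{\lambda,\mu}$ is
\[
\Delta_\mu\sum_{\lambda'\in W_\mu\lambda}z^{(\lambda',\mu)}\,.
\]
Set $q=1$ and $t_\theta=s_\theta$, where no $s_\theta\in\C^*$ is a root of unity. Then the $u_{\lambda,\mu}$ specialize to a basis of the algebra $\cU$ defined with these values.
\end{thm}

\begin{proof}
The series that satisfy $(Z_\theta)$ form a ring. Since $\theta$ is dominant, this ring contains $\cW^{\pm1}$ after extension of scalars. So $\iota^{\pm1}$ preserve $(Z_\theta)$. The same holds after specialization, because $(Z_\theta)$ is a condition on each term separately. Lemmas \ref{lem_daha}(i) and \ref{lem_laurent} now give $\iota^{-1}(\SH)\subset\cU$. For dominant $\mu$, the coefficient of $\kappa(y^\mu)$ differs from $\prod_{\alpha>0}(x^\alpha;q_\alpha)^{-1}_{(\mu,\alpha^\vee)}$ by a $W_\mu$-invariant unit of $\C_q[P]$. So Lemma \ref{lem_daha}(ii) gives elements $u_{\lambda,\mu}\in\iota^{-1}(\SH)$ of the required form. They are linearly independent. The following proof that they span applies also to the specialization.

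Let $F_\mu y^\mu$ be a leading term of $F\in\cU_0$. By Lemma \ref{lem_rank_one}(iv), $\mu$ is dominant and $F_\mu$ is $W_\mu$-invariant. Only finitely many dominant weights lie below a given one. So by subtracting leading terms, the elements $u_{\lambda,\mu}|_{t=0}$ span $\cU_0$. In particular, $\iota(\cU_0)$ consists of finite $W$-invariant sums.

Now let $F\in\cU$. Then $\iota(F)$ is $W$-invariant and satisfies $(Z_\theta)$ for $\theta\in\Theta$, so it satisfies every $(Z_\alpha)$. The factors of $\Delta_\mu$ are coprime to each other and to the denominators of $\cK$. Hence each leading coefficient $F_\mu$ is $\Delta_\mu$ times a $W_\mu$-invariant Laurent polynomial, and we subtract leading terms as before.

This shows that $\iota(\cU)=\SH$ is the set of elements of $\cS[t]$ that satisfy every $(Z_\alpha)$. This set is stable under $\tau_0^{\pm1}$, so $\cU$ is stable under $\tau^{\pm1}$.
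\end{proof}

\subsection{The toric model}\label{sec_toric}

Let $G$ have root system $\Sigma$ and character lattice $L$. Set $q=1$ and $t=s$ as in Theorem \ref{thm_cluster}, and let $T=\Spec\C[L\oplus L]$. For each $j\in J$, glue a second copy $T_j$ of this torus to $T$ along $\{1+z^{\gamma_j}\neq0\}$, using $\Ad\Psi_j$. This adds to $T$ the divisor $E_j=\{1+z^{\gamma_j}=0\}\subset T_j$. The divisors $E_j$ lie over distinct toric divisors of $T$, so the result
\[
U'=T\sqcup\bigsqcup_{j\in J}E_j
\]
is separated. It is smooth, and the invariant volume form of $T$ is regular and nowhere zero on it.

\begin{lemma}\label{lem_model}
The space $U=U_{G,-s}$ is a normal affine variety. It is isomorphic to $U'$ outside closed subsets of codimension at least two.
\end{lemma}

\begin{proof}
The general case is a finite quotient of the case $L=P$, so we assume $L=P$. By Theorem \ref{thm_cluster}, $\cO(U)=\cU=\cO(U')$. Comparing leading terms, this ring is generated by $\C[P]^W$ and finitely many $u_{\lambda,\mu}$, with $\mu$ a sum of distinct fundamental weights. It is the intersection of the valuation rings of the prime divisors of $U'$. So $U$ is normal, and each of its prime divisors is a divisor of $U'$. We must show that $U'\to U$ is birational and contracts no divisor.

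Let $U_0=\Spec\cU_0$. The elements $\tau^k(y^{\omega_i})\in\cU_0$ with $-2\leq k\leq1$ include coordinates on $T$ and on each $T_j$ with $j\notin\Theta$. So these tori are open in $U_0$. Through $\iota$, both $U_0$ and $U$ map to $T_G/W=\Spec\C[P]^W$. These maps are flat, since the coordinate rings are filtered with quotients $\C[P]^{W_\mu}$. Put $\delta=\prod_{\alpha\in\Sigma}(1+s_\alpha x^\alpha)$. By the conditions $(Z_\alpha)$, the map $U_0\to U$ is an isomorphism over $\{\delta\neq0\}$. By flatness, it remains to work over the generic points of $\{\delta=0\}$.

Let $T_G^\circ$ be the locus where $W$ acts freely. By comparison of leading terms and Galois descent, the pullback of $U$ to $T_G^\circ$ has coordinate ring
\[
\bigoplus_{\nu\in P}\cO(T_G^\circ)\prod_{\alpha\in\Sigma}(1+s_\alpha x^\alpha)^{[(\nu,\alpha^\vee)]_+}y^\nu\,,
\]
and the pullback of $U_0$ has coordinate ring $\bigoplus_\nu\cO(T_G^\circ)y^\nu$. Near a generic point of $\{1+s_\theta x^\theta=0\}$, the first space is the product of a torus with $\{YY'=1+s_\theta x^\theta\}$, and the second is the open subset $\{Y'\neq0\}$. So no divisor of $U_0$ is contracted. Moreover, over each component of $\{\delta=0\}\subset T_G/W$, the space $U$ has one further prime divisor, which must be a component of some $E_\theta$. The components of the hypersurfaces $\{1+s_\theta x^\theta=0\}$ are pairwise non-conjugate under $W$. Hence $\{\delta=0\}$ and $\bigsqcup_\theta E_\theta$ have the same number of components, and all components of the $E_\theta$ occur.
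\end{proof}

\section{The canonical scattering diagram}\label{sec_scattering}

From now on, $\Sigma$ and $L$ are the root system and the character lattice of $G^\vee$. We will see in \S\ref{sec_mirror} that the vectors \eqref{eq_seed} then give the incoming walls of $U_{G,\sfs}$. We define the scattering diagram in \S\ref{sec_def_scattering}, directly in its quantum form, and compute it in \S\ref{sec_calc_scattering}.

\subsection{Definition of the canonical scattering diagram}\label{sec_def_scattering}

We encode a scattering diagram by the ordered product of its walls, as in \cite{KS} and \cite[\S1.2]{GHKK}. A \emph{seed} is a family of linearly independent vectors $\gamma_j\in\Lambda$, with positive integers $d_j$ such that $\{\Lambda,\gamma_j\}\subset d_j\Z$. Put $\Gamma=\sum_j\Z_{\geq0}\gamma_j$, and let $\cG$ be the group of series $1+\sum_{\gamma\in\Gamma\setminus\{0\}}a_\gamma z^\gamma$ with $a_\gamma\in\FF$.

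For $b\in\Lambda\otimes\mathbb R$, let $\cG^b_+$, $\cG^b_0$, $\cG^b_-$, $\cG^b_{\geq0}$ and $\cG^b_{\leq0}$ be the subgroups in which the exponents $\gamma\neq0$ have $\{\gamma,b\}$ of the indicated sign. Every $h\in\cG$ has a unique factorization $h=h^b_+h^b_0h^b_-$. Let $\Omega_\gamma(h)$ be the coefficient of $z^\gamma$ in $\log h_0^\gamma$. It equals the coefficient of $z^\gamma$ in $h$, plus an expression in lower coefficients. So the $\Omega_\gamma(h)$ can be prescribed freely, and they determine $h$.

\begin{defn}
The \emph{canonical scattering diagram} of a seed is the element $g\in\cG$ with $\sum_\gamma\Omega_\gamma(g)z^\gamma=\sum_j\log\Psi_j$. For $p\in\Lambda$, let $c_p(F)$ be the coefficient of $z^p$ in $\Ad g^p_-(F)$. The \emph{quantum theta function} $\hvar_p$ is the series supported in $p+\Gamma$ with $c_{p'}(\hvar_p)=\delta_{p,p'}$ for all $p'$.
\end{defn}

The element $g_0^b$ is the wall-crossing at $b$, and the condition on $g$ says that the incoming walls are the $\Psi_j$. The functionals $c_p$ are unitriangular with respect to monomials. So $\hvar_p$ is well defined, and every Laurent polynomial has the formal expansion $F=\sum_pc_p(F)\hvar_p$. We have $\hvar_{(p,a)}=t^a\hvar_p$ for $p\in P\oplus P$ and $a\in\Z^\Theta$.

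If $\{\gamma,p\}=0$, then $z^\gamma$ commutes with $z^{p-\gamma}$. Therefore
\begin{equation}\label{eq_trace}
\Ad h\text{ does not change the coefficient of }z^p\text{ when }h\in\cG_0^p\,.
\end{equation}
For the same reason, $\Omega_\gamma$ is additive on $\cG_0^\gamma$. Hence
\begin{equation}\label{eq_additive}
\Omega_\gamma(h'hh'')=\Omega_\gamma(h')+\Omega_\gamma(h)+\Omega_\gamma(h'')\qquad\text{for }h'\in\cG^\gamma_{\geq0}\text{ and }h''\in\cG^\gamma_{\leq0}\,.
\end{equation}

By construction, the logarithms of $g$ and of its factors lie in the closed complex Lie algebra generated by the terms of the $\log\Psi_j$. The commutator with such a term preserves series with coefficients in $\C_q$. So the $c_p$ and the $\hvar_p$ are defined over $\C_q$. We write $\var_p$ for $\hvar_p$ at $q=1$.

\begin{rmk}\label{rmk_GHKK}
At $q=1$, the element $g$ gives the cluster scattering diagram with incoming wall functions $1+z^{\gamma_j}$, by \cite[\S1.2]{GHKK}. To any given order, a broken line that ends close enough to $p$ with final exponent $p$ does not bend; see the proof of \cite[Proposition 6.4]{GHKK}. With \eqref{eq_trace}, this shows that the theta functions defined by broken lines, expanded in the positive chamber, are dual to the $c_p$. So they are the $\var_p$.
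\end{rmk}

\subsection{Mutations}

The next lemma is the mutation invariance of \cite[Theorem 1.24, Proposition 3.6]{GHKK}. The quantum skew-symmetric case is treated in \cite{DM}. We give a proof because we need arbitrary $d_j$.

Fix an index $k$ of a seed, and put
\[
\sigma(b)=b+d_k^{-1}\{\gamma_k,b\}\gamma_k\,,\qquad S(b)=b+d_k^{-1}[\{\gamma_k,b\}]_+\gamma_k\,.
\]
The mutated seed has $\gamma_k'=-\gamma_k$ and $\gamma_j'=S(\gamma_j)$ for $j\neq k$, with the same $d_j$. We write $\Gamma'$, $g'$ and $c'_p$ for the objects attached to it. For a Laurent polynomial $F$, let $F^{\rm tr}(b)$ be the maximum of $\{p,b\}$ over the exponents $p$ of $F$.

\begin{lemma}\label{lem_mutation}
\begin{itemize}
\item[(i)] We have $g\Psi_k^{-1}=\overline\Psi_k^{-1}g'$. The series $\Psi_k^{-1}g$ is supported in $\Gamma\cap\sigma^{-1}\Gamma'$, a monoid that meets each coset of $\Z\gamma_k$ in a finite set.
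\item[(ii)] If $F$ and $F'=\Ad\Psi_k(F)$ are Laurent polynomials, then $c'_{Sp}(F')=c_p(F)$ and $(F')^{\rm tr}(Sb)=F^{\rm tr}(b)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\cA$ be the ring of series $u$ supported in $\Gamma\cap\Gamma'$ such that $u^*=\Ad\Psi_k^{-1}(u)$ is supported in $\Gamma\cap\sigma^{-1}\Gamma'$. It is graded by $\Lambda/\Z\gamma_k$. Along a coset of $\Z\gamma_k$, the set $\Gamma$ is bounded below, while $\Gamma'$ and $\sigma^{-1}\Gamma'$ are bounded above. So the components of $u$ and $u^*$ are Laurent polynomials. For $u\in\cA$ with constant term $1$, formula \eqref{eq_Ad} allows us to put
\[
h=u\Psi_k=\Psi_ku^*\,,\qquad h'=\overline\Psi_ku=\sigma(u^*)\overline\Psi_k\,.
\]
Let $\gamma\notin\Z\gamma_k$. By \eqref{eq_additive},
\[
\Omega_\gamma(h)=\Omega_{S\gamma}(h')=\begin{cases}\Omega_\gamma(u)&\text{if }\{\gamma_k,\gamma\}\leq0\,,\\ \Omega_\gamma(u^*)&\text{if }\{\gamma_k,\gamma\}\geq0\,.\end{cases}
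\]
In particular, $\Omega_\gamma(h)=0$ unless $\gamma\in\Gamma\cap S^{-1}\Gamma'$. For $\gamma$ in this set, \eqref{eq_Ad} shows that $\cA$ contains $z^\gamma$ in the first case, and $\Ad\Psi_k(z^\gamma)$ in the second. Adding a multiple of this element to $u$ changes $\Omega_\gamma(h)$ at will. It affects the other invariants only in higher degree modulo $\gamma_k$. The positive multiples of $\gamma_j$, for $j\neq k$, lie in $\Gamma\cap S^{-1}\Gamma'$. So by induction on the degree, we can choose $u$ with $h=g$. Then $h'$ has the same invariants as $g'$, and $h'=g'$.

(ii) We use \eqref{eq_trace}. If $\{\gamma_k,p\}\leq0$, then $c_p(F)$ and $c'_{Sp}(F')$ both equal the coefficient of $z^p$ in $\Ad u^p_-(F')$. If $\{\gamma_k,p\}\geq0$, they both equal the coefficient of $z^p$ in $\Ad (u^*)^p_-(F)$, because $\Ad\overline\Psi_k(F')=\sigma(F)$. Similarly, $\Ad\Psi_k$ preserves the top degree for $\{\cdot,b\}$ when $\{\gamma_k,b\}\leq0$, and $\Ad\overline\Psi_k$ preserves the top degree for $\{\cdot,\sigma b\}$ when $\{\gamma_k,b\}\geq0$.
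\end{proof}

We return to the seed \eqref{eq_seed}, and mutate at all the indices $(i,1)$. We have
\[
\{\gamma_{i,1},\gamma_{k,1}\}=0\,,\qquad\{\gamma_{i,1},\gamma_{k,2}\}=(\alpha_i,\alpha_k)\,,\qquad\{\gamma_{i,1},\gamma_\theta\}=-(\alpha_i,\theta)\leq0\,.
\]
So the new seed consists of $-\gamma_{i,1}=\tau_0\gamma_{i,2}$, of $\gamma_{i,2}+2\gamma_{i,1}=\tau_0\gamma_{i,1}$, and of $\gamma_\theta=\tau_0\gamma_\theta$. It is the image of the old seed under $\tau_0$. Lemma \ref{lem_mutation} gives
\begin{equation}\label{eq_twist_g}
g\Psi_{\rm I}^{-1}=\tau_0(\Psi_{\rm II}^{-1}g)\,.
\end{equation}
For $F\in\cU$, it also gives
\begin{equation}\label{eq_twist_c}
c_{\ttr p}(\tau F)=c_p(F)\,,\qquad(\tau F)^{\rm tr}(\ttr b)=F^{\rm tr}(b)\,,
\end{equation}
where $\ttr$ is the piecewise linear bijection
\[
\ttr(\lambda,\mu,a)=\Bigl(\lambda+\mu,\ \mu+\sum_i[-(\lambda+\mu,\alpha_i^\vee)]_+\alpha_i,\ a\Bigr)\,.
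\]

\subsection{Calculation of the canonical scattering diagram}\label{sec_calc_scattering}

We regard $\cW$ as an element of $\cG$ through the expansion $\cW^\downarrow$, and we put $\cW'=\Psi_{\rm II}\,\tau_0^{-1}(\Psi_{\rm II})\,\tau_0^{-2}(\Psi_{\rm II})\cdots$.

\begin{thm}\label{thm_scattering}
There is a power series $\cM$ in the $x^{-\alpha_i}$, independent of $t$, such that
\[
g=\cW'\cdot\cM\prod_{\alpha\in\Sigma}\Psi_{q_\alpha}(t_\alpha x^\alpha)\cdot\cW\,.
\]
\end{thm}

\begin{proof}
Factorize $g=g_+g_0g_-$ at the point $b=(\rho,0)$, which is fixed by $\tau_0$. We have $\Psi_{\rm I}\in\cG^b_-$ and $\Psi_{\rm II}\in\cG^b_+$. So \eqref{eq_twist_g} gives
\[
g_+=\tau_0(\Psi_{\rm II}^{-1}g_+)\,,\qquad g_0=\tau_0(g_0)\,,\qquad g_-\Psi_{\rm I}^{-1}=\tau_0(g_-)\,.
\]
Hence $\cW'^{-1}g_+$, $g_0$ and $g_-\cW^{-1}$ are fixed by $\tau_0$. Every $(\lambda,\mu,a)\in\Gamma$ satisfies
\begin{equation}\label{eq_cone}
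\lambda\leq\sum_\theta a_\theta\theta\,,
\end{equation}
so a $\tau_0$-orbit contained in $\Gamma$ has $\mu=0$. It follows that $g_+=\cW'$, that $g_-=\cW$, and that $g_0$ is a series in $x$ and $t$. Write $g_0=\cM e^H$ with $\cM=g_0|_{t=0}$.

We claim that the coefficient $h(x)$ of each $t^a$ in $H$ is a $W$-invariant Laurent polynomial. We have $\Ad\cW^{-1}(e^H)=(g|_{t=0})^{-1}g$, and the right side is unchanged if $g$ is replaced by $\Psi_{i,1}^{-1}g$. So by Lemma \ref{lem_mutation}(i), $\Ad\cW^{-1}(h)$ has finitely many terms in each coset of $\Z\gamma_{i,1}$, for every $i$. By Lemma \ref{lem_laurent}, every element of $\FF[P]^W$ has the same property.

By \eqref{eq_cone}, $h$ has finitely many dominant exponents. Subtract an element of $\FF[P]^W$ to remove them. Suppose that the remainder is nonzero, and let $\lambda$ be a maximal exponent in it. After we apply $\Ad\cW^{-1}$, the part of degree $\lambda$ in $x$ is a nonzero multiple of $\Ad\Psi_{\rm I}^{-1}(x^\lambda)$. Since $(\lambda,\alpha_i^\vee)<0$ for some $i$, formula \eqref{eq_Ad} shows that this has infinitely many terms in a coset of $\Z\gamma_{i,1}$. This contradiction proves the claim.

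Finally, let $\gamma=(\lambda,0,a)$ with $\lambda$ dominant and $a\neq0$. Then $\cW'\cM\in\cG^\gamma_{\geq0}$ and $\cW\in\cG^\gamma_{\leq0}$, and neither involves $t$. By \eqref{eq_additive}, the coefficient of $z^\gamma$ in $H$ is $\Omega_\gamma(g)$. So the dominant part of $H$ is $\sum_{\theta\in\Theta}\log\Psi_\theta$, and $W$-invariance determines $H$.
\end{proof}

\section{The quantum intrinsic mirror algebra}\label{sec_quantum}

The \emph{quantum intrinsic mirror algebra} of $U=U_{G,\sfs}$ is the module
\[
\widehat R_U=\bigoplus_{p\in L\oplus L}\C_q[t]\,\hvar_p\,.
\]
We bound degrees in $t$ in \S\ref{sec_bound}. We then prove in \S\ref{sec_calc_quantum} that $\widehat R_U$ is an algebra, and identify it.

\subsection{A bound on the degree}\label{sec_bound}

Put $\Phi=\prod_{\alpha>0}\Psi_{q_\alpha}(t_\alpha x^\alpha)$, so that $\Ad\Phi(y^\nu)=\Delta_\nu^{-1}y^\nu$. For $F\in\cU$, put $\widetilde F=\Ad(\Phi\cW)(F)$. The element $\iota(F)$ satisfies every $(Z_\alpha)$, and the rational function $\Delta_\nu$ has degree $\ell(\nu)$ in $t$. Therefore
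\begin{equation}\label{eq_degree}
\widetilde F_\nu\in\cK[t]\qquad\text{and}\qquad\deg_t\widetilde F_\nu\leq\deg_tF-\ell(\nu)\,.
\end{equation}
We call a series \emph{unipotent} if it has the form $1+\sum_{\beta>0}v_\beta y^{-\beta}$. We call it \emph{bounded} if each $v_\beta$ is a polynomial in $t$ of degree at most $\ell(\beta)$. Bounded unipotent series form a group.

\begin{lemma}\label{lem_bound}
Let $b=(\lambda,\mu)$, where $\lambda$ and $\mu$ are strictly dominant real weights. Assume that $\{p,b\}\neq0$ for all nonzero $p\in P\oplus P$. Then $g^b_-=\cV^{-1}\Phi\cW$ for a bounded unipotent series $\cV$.
\end{lemma}

\begin{proof}
The factors $\cW'$, $\cM$ and $\Psi_{q_\alpha}(t_\alpha x^\alpha)$ with $\alpha<0$ in Theorem \ref{thm_scattering} lie in $\cG^b_+$, and $\Phi$ lies in $\cG^b_-$. Put $\widetilde\cW=\Ad\Phi(\cW)$. It is unipotent, so $\widetilde\cW_0^b=1$, and we get
\[
g^b_-=(\widetilde\cW\Phi)^b_-=(\widetilde\cW^b_+)^{-1}\Phi\cW\,.
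\]
We must show that $\widetilde\cW^b_+$ is bounded.

Let $\cR_1$ be the localization of $\FF[P][t]$ at the binomials $1-q^rx^\beta$ with $\beta>0$. Let $\cR_2$ be its localization at the binomials $1+q^rt_\alpha x^\alpha$ with $\alpha>0$. The coefficients of $\widetilde\cW$ lie in the ring generated by $\cR_1$ and $\cR_2$. This ring has an expansion $\downarrow$ in $t$ and the $x^{-\alpha_i}$, which is the one used in $\cG$. It also has an expansion $\uparrow$ in the $x^{\alpha_i}$. The two expansions agree on $\cR_2$.

We first separate the two kinds of poles. Theorem \ref{thm_cluster} gives $F,F'\in\cU$ of degree $\ell(\rho)$ in $t$, whose only leading terms are $\Delta_\rho y^\rho$ and $x^\rho\Delta_\rho y^\rho$. Put
\[
X_1=\widetilde{F'}\,\widetilde F^{-1}\,,\qquad X_2=\Ad\Phi(F')\Ad\Phi(F)^{-1}\,,
\]
so that $X_1=\Ad\widetilde\cW(X_2)$. Each $x^{-\rho}X_k$ is unipotent with coefficients in $\cR_k$, and $x^{-\rho}X_1$ is bounded by \eqref{eq_degree}. There is a unique unipotent series $\cV_k$ with $X_k\cV_k=\cV_kx^\rho$. Indeed, the recursion for its coefficients only requires division by $(q^{-(\rho,\beta)}-1)x^\rho$. This also shows that $\cV_k$ has coefficients in $\cR_k$, and that $\cV_1$ is bounded. By uniqueness,
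\begin{equation}\label{eq_split}
\widetilde\cW=\cV_1\cV_2^{-1}\,.
\end{equation}

Call a monomial $x^\nu y^{-\beta}t^a$ positive or negative according to the sign of $\{(\nu,-\beta),b\}=-(\beta,\lambda)-(\nu,\mu)$. Let $v_\beta y^{-\beta}$ be a term of $\cV_1$. As $\mu$ is strictly dominant, $v_\beta^\downarrow y^{-\beta}$ has finitely many negative terms, and $v_\beta^\uparrow y^{-\beta}$ has finitely many positive terms. Let $\psi y^{-\beta}$ be the sum of all these terms, so that $\psi\in\FF[P][t]$ and $\deg_t\psi\leq\ell(\beta)$. Multiply both $\cV_1$ and $\cV_2$ on the right by $1-\psi y^{-\beta}$, and do this for all $\beta$ in order of increasing height. Then \eqref{eq_split} still holds, $\cV_k$ still has coefficients in $\cR_k$, and $\cV_1$ is still bounded. In addition, all terms of $\cV_1^\downarrow-1$ are now positive, and all terms of $\cV_1^\uparrow-1$ are negative.

By \eqref{eq_support}, all terms of $\widetilde\cW^\uparrow-1$ are negative. By \eqref{eq_split}, so are those of $\cV_2^\uparrow-1=\cV_2^\downarrow-1$. Thus the expansion $\downarrow$ of \eqref{eq_split} writes $\widetilde\cW$ as a positive unipotent series times a negative one. Such a factorization is unique, so $\widetilde\cW^b_+=\cV_1^\downarrow$.
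\end{proof}

\subsection{Calculation of the quantum intrinsic mirror algebra}\label{sec_calc_quantum}

For $p\in P\oplus P$ and $n\in\Z$, write $\ttr^n(p)=(\lambda_n,\mu_n)$. Then
\begin{equation}\label{eq_dynamics}
\lambda_{n+1}-\lambda_n=\mu_n\,,\qquad\mu_n-\mu_{n-1}=\sum_i[-(\lambda_n,\alpha_i^\vee)]_+\alpha_i\,.
\end{equation}

\begin{lemma}\label{lem_dynamics}
\begin{itemize}
\item[(i)] For every $p\in P\oplus P$, there is $(\lambda,\mu)\in\Pi$ with $\ttr^n(p)=(\lambda+n\mu,\mu)$ for $n\gg0$. This is a bijection between $P\oplus P$ and $\Pi$, which we write as $p=[\lambda,\mu]$.
\item[(ii)] Given finite sets $K_n\subset P$, only finitely many $p$ satisfy $\lambda_n\in K_n-Q_+$ for all $n\in\Z$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The element $F=\iota^{-1}(\sum_{\nu\in W\rho}x^\nu)$ of $\cU$ is fixed by $\tau$, and contains the monomial $x^{-\rho}$. By \eqref{eq_twist_c}, $(\rho,\mu_n)\leq F^{\rm tr}(\ttr^np)=F^{\rm tr}(p)$. By \eqref{eq_dynamics}, the sequence $\mu_n$ is nondecreasing, so it is eventually constant. Then $\lambda_n=\lambda+n\mu$ is dominant for all large $n$, which means that $(\lambda,\mu)\in\Pi$. Conversely, a pair $(\lambda,\mu)\in\Pi$ arises from the point $\ttr^{-n}(\lambda+n\mu,\mu)$ with $n\gg0$, and from no other point.

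(ii) Suppose there are infinitely many. The map $\ttr$ is a homogeneous homeomorphism. So by rescaling and passing to a limit, we find a nonzero real solution of \eqref{eq_dynamics} in which every $\lambda_n$ has nonpositive coordinates in the basis $(\alpha_i)$. Each coordinate is a convex function of $n\in\Z$ that is bounded above, so it is constant. Hence $\mu_n=0$, and $\lambda_0$ is dominant by \eqref{eq_dynamics}. A dominant vector with nonpositive coordinates is zero, which is a contradiction.
\end{proof}

We can now prove Theorem \ref{thm_intro_2}, in the following form.

\begin{thm}\label{thm_quantum}
The elements $\hvar_p$ with $p\in P\oplus P$ form a $\C_q[t]$-basis of $\cU$. The map $\iota$ restricts to an isomorphism of algebras $\widehat R_U\simeq\SH_{q,\sft}(G^\vee)$.
\end{thm}

\begin{proof}
Fix $(\lambda,\mu)\in\Pi$ and put $u=u_{\lambda,\mu}$. We study $c_{(p,a)}(u)$ for $p=[\lambda',\mu']$. It vanishes unless all $a_\theta\geq0$, and we write $|a|=\sum a_\theta$.

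Choose $n$ so large that $p_n=\ttr^n(p)$ equals $(\lambda'+n\mu',\mu')$ and has both components dominant. Put $F=\tau^n(u)$. By \eqref{eq_twist_c}, $c_{(p,a)}(u)=c_{(p_n,a)}(F)$. Only finitely many terms of $g$ contribute to this number. Choose $b$ as in Lemma \ref{lem_bound}, so close to $p_n$ that $g^b_-\in\cG_0^{p_n}g_-^{p_n}$ to the relevant order. By \eqref{eq_trace}, $c_{(p,a)}(u)$ is the coefficient of $t^az^{p_n}$ in
\[
\Ad g^b_-(F)=\Ad\cV^{-1}(\widetilde F)\,.
\]
The only leading term of this series is $\sum_{\nu\in W_\mu\lambda}z^{(\nu+n\mu,\mu)}$. Since $\deg_tF=\ell(\mu)$ and $\cV$ is bounded, \eqref{eq_degree} shows that the coefficient of $y^{\mu'}$ has degree at most $\ell(\mu)-\ell(\mu')$ in $t$. We conclude that $c_{[\lambda,\mu]}(u)=1$, and that every other nonzero $c_{(p,a)}(u)$ has
\[
\mu'<\mu\qquad\text{and}\qquad|a|\leq\ell(\mu)-\ell(\mu')\leq\ell(\mu)\,.
\]

Suppose that $c_{(p,a)}(u)\neq0$. For every $n\in\Z$, \eqref{eq_twist_c} shows that $(\ttr^np,a)$ is the sum of an exponent of $\tau^n(u)$ and an element of $\Gamma$. As $|a|\leq\ell(\mu)$, \eqref{eq_cone} gives $\lambda_n\in K_n-Q_+$ for a finite set $K_n$ that depends only on $u$ and $n$. By Lemma \ref{lem_dynamics}(ii), there are finitely many such $(p,a)$.

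Thus $u_{\lambda,\mu}-\hvar_{[\lambda,\mu]}$ is a finite $\C_q[t]$-linear combination of the $\hvar_{[\lambda',\mu']}$ with $\mu'<\mu$. By induction on $\mu$, every $\hvar_p$ lies in $\cU$. They form a basis, because the $u_{\lambda,\mu}$ do. Finally, $\hvar_p$ is homogeneous of degree $p$ for the grading by $(P/Q)^2$. So the last assertion follows from Theorem \ref{thm_cluster}.
\end{proof}

\section{The intrinsic mirror algebra}\label{sec_mirror}

We define the curve counts in \S\ref{sec_def_mirror}, and prove Theorem \ref{thm_intro_1} in \S\ref{sec_calc_mirror}. The case $G=PGL(2)$ is made explicit in \S\ref{sec_cubic}.

\subsection{Definition of the intrinsic mirror algebra}\label{sec_def_mirror}

Let $V$ be a smooth variety that is birational to a torus with cocharacter lattice $N$. Assume that the invariant volume form is regular and nowhere zero on $V$. A nonzero $p\in N$ is $|p|$ times the primitive vector of a toric divisor $D_p$, and we put $|0|=0$. The $D_p$ are the divisors over $V$ along which the volume form has a pole, so the set $N$ depends only on $V$ and its volume form.

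Given $p_1,\dots,p_k\in N$, choose a smooth variety $\overline V\supset V$ whose boundary $\partial=\overline V\setminus V$ is a disjoint union of smooth models of the divisors $D_{p_l}$. Fix very general points $\zeta_1,\dots,\zeta_k\in\mathbb A^1$ and $v\in V$. A \emph{curve of type $(p_1,\dots,p_k)$} is a morphism $\phi\colon\mathbb P^1\to\overline V$ with
\[
\phi(\infty)=v\,,\qquad\phi^*\partial=\sum_l|p_l|\,\zeta_l\,,\qquad\phi(\zeta_l)\in D_{p_l}\text{ if }p_l\neq0\,.
\]

\begin{lemma}\label{lem_free}
The curves of a given type avoid any prescribed closed subset of $\overline V$ of codimension at least two, and are transverse to any prescribed reduced divisor in $V$.
\end{lemma}

\begin{proof}
This is the usual argument for free curves; compare \cite[\S3]{KY}. Let $v$ vary. The tangent space at $\phi$ to the resulting space of maps is $H^0(\phi^*T_{\overline V}(-\log\partial))$. By generic smoothness, when $v$ is very general, the bundle $\phi^*T_{\overline V}(-\log\partial)$ is generated by its sections at $\infty$. It has degree zero, so it is trivial. Hence the space of maps is smooth of dimension $\dim V$ at $\phi$, and evaluation at any point of $\mathbb P^1$ is a submersion to $V$ or to $\partial$. So the maps that violate the conclusion form families of dimension less than $\dim V$, and none of them sends $\infty$ to a very general point.
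\end{proof}

In particular, the curves do not depend on $\overline V$, and they do not change if $V$ is modified in codimension two.

We apply \S\ref{sec_toric} to $G$, whose root system is $\Sigma^\vee$ and whose character lattice is the dual $L^*$ of $L$. Let $\overline\gamma_j\in L\oplus L$ consist of the first two components of $\gamma_j$. The corresponding vectors for $G$ are $\gamma_j^\vee=\overline\gamma_j/d_j\in L^*\oplus L^*$. We identify the cocharacter lattice of $T=\Spec\C[L^*\oplus L^*]$ with $N=L\oplus L$, by pairing $p\in N$ with a character $z^{p'}$ through $\{p,p'\}$. Put $s_j=1$ for $j\notin\Theta$, and $s=-\sfs$ on $\Theta$. By \eqref{eq_Ad}, along the divisor $E_j$,
\begin{equation}\label{eq_valuation}
z^{p'}\text{ has order }\{\overline\gamma_j,p'\}\qquad\text{and}\qquad1+s_jz^{\gamma_j^\vee}\text{ has order }1\,.
\end{equation}
By Lemma \ref{lem_model}, we may take for $V$ the smooth locus of $U=U_{G,\sfs}$. Define
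\[
\langle p_1,\dots,p_k\rangle=\sum_\phi\prod_{\theta\in\Theta}t_\theta^{\deg\phi^*E_\theta}\,,
\]
where $\phi$ runs over the curves of type $(p_1,\dots,p_k)$.

\begin{defn}
An \emph{intrinsic mirror algebra} $R_U$ is a commutative associative $\C[t]$-algebra with basis $(\var_p)_{p\in N}$ and unit $\var_0$, such that the coefficient of $\var_0$ in $\var_{p_1}\cdots\var_{p_k}$ is $\langle p_1,\dots,p_k\rangle$ for all $k\geq2$ and all $p_1,\dots,p_k\in N$.
\end{defn}

\subsection{Calculation of the intrinsic mirror algebra}\label{sec_calc_mirror}

We use the following special case of \cite[Theorem 1.1]{Man}. The description of cluster log pairs as blow-ups is in \cite[\S2.1]{Man}.

\begin{thm}[Mandel]\label{thm_mandel}
Let $\widehat N$ be a lattice, and let $(n_j)_{j\in J}$ and $(m_j)_{j\in J}$ be parts of bases of $\widehat N$ and of its dual. Assume that the matrix $(m_j(n_k))$ is skew-symmetrizable. Take a smooth projective toric variety with a sufficiently fine fan in $\widehat N\otimes\mathbb R$. Let $Y$ be its blow-up along the hypersurfaces $\{1+z^{m_j}=0\}\subset D_{n_j}$, and let $D$ be the strict transform of the toric boundary. Assume that $Y\setminus D$ contains no complete curve.

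Then the number of curves of type $(p_1,\dots,p_k)$ in $Y\setminus D$ is the coefficient of $\var_0$ in $\var_{p_1}\cdots\var_{p_k}$, where the $\var_p$ are the theta functions of \cite{GHKK} for the incoming walls $(m_j^\perp,1+z^{n_j})$.
\end{thm}

\begin{lemma}\label{lem_counts}
Let $\sfs$ be very general, and let $\var_p$ be the theta functions of \S\ref{sec_def_scattering}. Then the coefficient of $\var_0$ in $\var_{p_1}\cdots\var_{p_k}$, over $\C[t]$, is $\langle p_1,\dots,p_k\rangle$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem_model} and \ref{lem_free}, we may count curves in $U'$, and they are transverse to the $E_j$. Let $A_j$ be the monic polynomial that cuts out $\phi^{-1}(E_j)$, and let $a_j$ be its degree. By \eqref{eq_valuation}, as a rational map to $T$,
\begin{equation}\label{eq_curve}
\phi(\zeta)=v\prod_l(\zeta-\zeta_l)^{p_l}\prod_jA_j(\zeta)^{\overline\gamma_j}\,,\qquad\text{with}\qquad\sum_lp_l+\sum_ja_j\overline\gamma_j=0\,.
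\end{equation}
Conversely, \eqref{eq_curve} defines such a curve exactly when the roots of the $A_j$ are distinct from each other and from the $\zeta_l$, and each root of $A_j$ is a simple zero of $1+s_j\phi^*z^{\gamma_j^\vee}$. Translating $T$ changes the constants $s_j$ with $j\notin\Theta$ arbitrarily. So we may assume that the whole family $(s_j)_{j\in J}$ is very general.

The vectors $\overline\gamma_j$ and $\gamma_j^\vee$ are not parts of bases, so we enlarge the lattice. Put
\[
\widehat N=N\oplus\Z^J\oplus\Z^J\,,\qquad n_j=(\overline\gamma_j,e_j,0)\,,\qquad m_j=(\gamma_j^\vee,0,e_j^*)\,.
\]
Then $m_j(n_k)=\{\gamma_k,\gamma_j\}/d_j$ is skew-symmetrizable. The variety $Y\setminus D$ maps to the affine toric variety of the cone spanned by the $n_j$, and the nonempty fibers are points and affine lines. So it contains no complete curve, and Theorem \ref{thm_mandel} applies.

Fix $a\in\Z^J$, and consider the curves in $Y\setminus D$ of type
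\[
(p_1,-a,0),\ (p_2,0,0),\ \dots,\ (p_k,0,0)\,.
\]
They have a description of the same form as \eqref{eq_curve}. Its third component is a very general constant $(s_j)$. Its second component imposes $\deg A_j=a_j$, and is determined by the $A_j$ and the chosen point. Its first component is \eqref{eq_curve}. So these curves are in bijection with the curves in $U'$ of type $(p_1,\dots,p_k)$ and degrees $a_j$.

Put $t_j=z^{(0,e_j,0)}$. These monomials are fixed by all wall-crossings, so $\var_{(p,a,0)}=t^a\var_{(p,0,0)}$. By Theorem \ref{thm_mandel}, the number of curves above is the coefficient of $t^a\var_0$ in $\prod_l\var_{(p_l,0,0)}$. By Remark \ref{rmk_GHKK}, setting $t_j=1$ for $j\notin\Theta$ turns $\var_{(p,0,0)}$ into $\var_p$. This specialization loses nothing, since the second equation in \eqref{eq_curve} determines all the $a_j$ from the $a_\theta$.
\end{proof}

The following statement contains Theorem \ref{thm_intro_1}.

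\begin{thm}\label{thm_classical}
Let $G$ be a connected simple algebraic group, and let $U=U_{G,\sfs}$ with $\sfs$ very general. There is a unique intrinsic mirror algebra $R_U$, and $\iota$ induces an isomorphism $R_U\simeq\SH_{1,-t}(G^\vee)$.
\end{thm}

\begin{proof}
Set $q=1$ in Theorem \ref{thm_quantum}. The $\var_p$ with $p\in N$ then form a $\C[t]$-basis of an algebra of Laurent polynomials that is isomorphic to $\SH_{1,-t}(G^\vee)$. By Lemma \ref{lem_counts}, it is an intrinsic mirror algebra.

The counts with $k=2$ and $k=3$ determine the product, provided that the pairing $\langle p_1,p_2\rangle$ is nondegenerate. Let $F\neq0$ be in our algebra, and let $p\in\Lambda$ be an exponent of $F$ that is minimal for the order defined by $\Gamma$. Since $g^0_-=1$, the number $c_0(F\var_{-p})$ is the constant term of $F\var_{-p}$. By minimality, this is the coefficient of $z^p$ in $F$, which is nonzero. As $\var_{-p}$ is a basis element times a Laurent monomial in $t$, the pairing is nondegenerate.
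\end{proof}

\begin{rmk}
If $U$ is smooth, as it is for $G=SL(n)$, our counts are those of Keel and Yu \cite{KY}. If $G\neq Sp(2n)$, the divisors $E_j$ are irreducible, so the contact orders and the degrees $a_\theta$ determine the class of a curve. For $G=Sp(2n)$ with $n\geq1$, three of the $E_j$ have two components, and our family is a base change of the family that records all curve classes.
\end{rmk}

\subsection{The cubic surface with three nodes}\label{sec_cubic}

Let $G=PGL(2)$, so that $\Sigma=A_1$ and $L=P=\Z\omega$. The vectors $\overline\gamma_j$ are $2v_1$, $2v_2$ and $2v_3$, where
\[
v_1=(0,-\omega)\,,\qquad v_2=(-\omega,\omega)\,,\qquad v_3=(\omega,0)
\]
span the rays of the fan of $\mathbb P^2$. So $U'$ is open in the blow-up of $\mathbb P^2$ at a subscheme of length two on each coordinate line, which is the surface of \cite{BC}.

Put $Z_1=z^{2v_1}$, $Z_2=z^{2v_2}$ and $Z_3=tz^{2v_3}$. With indices modulo $3$, we have
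\[
\var_{v_i}=z^{v_i}(1+Z_{i+1}+Z_{i+1}Z_{i+2})\,.
\]
Indeed, the right side lies in $\cU$, and has the leading term of some $u_{\lambda,\mu}$ with $\mu\in\{0,\omega\}$. These weights are minimal among dominant weights, so it is a theta function by the proof of Theorem \ref{thm_quantum}. Multiplying out gives
\[
\var_{v_1}\var_{v_2}\var_{v_3}=\var_{v_1}^2+\var_{v_2}^2+t\,\var_{v_3}^2+1+t^2-2t\,.
\]
This is the equation of \cite[Theorem 1.1]{BC} under the substitution $t^C\mapsto t^{C\cdot E_3}$. A curve class $C$ is determined by $C\cdot E_3$ and by its degrees along the three boundary lines. These degrees can be read from the contact orders, so the two equations are equivalent.

\begin{thebibliography}{99}

\bibitem{ACCERV} M.~Alim, S.~Cecotti, C.~C\'ordova, S.~Espahbodi, A.~Rastogi and C.~Vafa, \emph{$\mathcal N=2$ quantum field theories and their BPS quivers}, Adv. Theor. Math. Phys. 18 (2014).

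\bibitem{BFZ} A.~Berenstein, S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras III: upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).

\bibitem{BZ} A.~Berenstein and A.~Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. 195 (2005).

\bibitem{Bou_vertex} P.~Bousseau, \emph{The quantum tropical vertex}, Geom. Topol. 24 (2020).

\bibitem{Bou_skein} P.~Bousseau, \emph{Strong positivity for the skein algebras of the $4$-punctured sphere and of the $1$-punctured torus}, Comm. Math. Phys. 398 (2023).

\bibitem{BC} P.~Bousseau and S.~Chattopadhyay, \emph{Intrinsic mirror symmetry for orbifold cubic surfaces and the $A_1$ spherical DAHA}, arXiv:2609.38556.

\bibitem{CW} S.~Cautis and H.~Williams, \emph{Cluster theory of the coherent Satake category}, J. Amer. Math. Soc. 32 (2019).

\bibitem{Ch} I.~Cherednik, \emph{Double affine Hecke algebras}, London Math. Soc. Lecture Note Ser. 319, Cambridge University Press, 2005.

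\bibitem{DM} B.~Davison and T.~Mandel, \emph{Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. 226 (2021).

\bibitem{DFK} P.~Di Francesco and R.~Kedem, \emph{Macdonald duality and the proof of the quantum $Q$-system conjecture}, arXiv:2112.09798.

\bibitem{FFJMM} B.~Feigin, E.~Feigin, M.~Jimbo, T.~Miwa and E.~Mukhin, \emph{Fermionic formulas for eigenfunctions of the difference Toda Hamiltonian}, Lett. Math. Phys. 88 (2009).

\bibitem{GKV} V.~Ginzburg, M.~Kapranov and E.~Vasserot, \emph{Residue construction of Hecke algebras}, Adv. Math. 128 (1997).

\bibitem{GHK} M.~Gross, P.~Hacking and S.~Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. Inst. Hautes \'Etudes Sci. 122 (2015).

\bibitem{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem{GHKS} M.~Gross, P.~Hacking, S.~Keel and B.~Siebert, \emph{The mirror of the cubic surface}, arXiv:1910.08427.

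\bibitem{GS} M.~Gross and B.~Siebert, \emph{Intrinsic mirror symmetry}, arXiv:1909.07649.

\bibitem{KY} S.~Keel and T.~Y.~Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. 198 (2023).

\bibitem{KS} M.~Kontsevich and Y.~Soibelman, \emph{Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry}, arXiv:1303.3253.

\bibitem{Mac} I.~G.~Macdonald, \emph{Affine Hecke algebras and orthogonal polynomials}, Cambridge Tracts in Math. 157, Cambridge University Press, 2003.

\bibitem{Man} T.~Mandel, \emph{Theta bases and log Gromov--Witten invariants of cluster varieties}, Trans. Amer. Math. Soc. 374 (2021); arXiv:1903.03042.

\bibitem{Ob} A.~Oblomkov, \emph{Double affine Hecke algebras and Calogero--Moser spaces}, Represent. Theory 8 (2004).

\bibitem{SS} G.~Schrader and A.~Shapiro, \emph{$K$-theoretic Coulomb branches of quiver gauge theories and cluster varieties}, arXiv:1910.03186.

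\end{thebibliography}

\end{document}
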